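# The noncommutative Amir–Cambern problem: rigidity of simple C\*-algebras and separable counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a C\*-algebra at completely bounded Banach–Mazur distance less than $1+\varepsilon_0$ from a unital simple C\*-algebra is isomorphic to it, where $\varepsilon_0>0$ is universal. This follows from an extension of Sakai's derivation theorem to all degrees of completely bounded cohomology. Without simplicity the statement fails, even for separable exact algebras at distance exactly 1. We also construct non-isomorphic unital simple separable exact C\*-algebras that are $\varepsilon$-isomorphic for every $\varepsilon>0$, answering a question of Vignati.

## 1. Introduction

### The problems and previous results

Amir and Cambern proved that commutative C\*-algebras at Banach–Mazur distance less than 2 are isomorphic. The noncommutative version concerns the distance
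$$d_{cb}(A,B)=\inf\{\|T\|_{cb}\|T^{-1}\|_{cb}: T:A\to B\text{ a linear isomorphism}\}.$$

**Problem 1.** For which C\*-algebras does $d_{cb}(A,B)$ close to 1 force $A\cong B$? Is separability enough?

Ricard and Roydor [RR] gave a positive answer for von Neumann algebras and for separable nuclear C\*-algebras. They derived non-separable counterexamples from Choi and Christensen [CC].

There is also a nonlinear version. An *$\varepsilon$-isomorphism* is a map, not necessarily linear, which on unit balls preserves the \*-algebra operations and the norm, and is surjective, all up to $\varepsilon$.

**Problem 2** ([V, Question 5.8]; see also [AFT]). Is there $\varepsilon>0$ such that $\varepsilon$-isomorphic unital separable C\*-algebras are isomorphic?

The answer is positive for nuclear algebras, by Alekseev–Farah–Thom [AFT] and Roydor [Ro], building on [CSSWW].

For subalgebras of a common C\*-algebra, let $d_{KK}(A,B)$ be the supremum over $k$ of the Hausdorff distances between the unit balls of $M_k(A)$ and $M_k(B)$. The strongest previous negative result for separable algebras is in a preprint of OpenAI [O1]. It gives arbitrarily close separable C\*-algebras that are not unitarily conjugate, and expressly makes no assertion of abstract non-isomorphism.

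On the cohomological side, Sakai [Sa] proved that $H^1(A,A)=0$ for unital simple $A$. For von Neumann algebras, Christensen and Sinclair proved that $H^n_{cb}(M,M)=0$ (see [SS]). The preprints [O2, O3] prove vanishing of bounded cohomology and Kadison–Kastler stability for von Neumann algebras. These results do not cover general simple C\*-algebras.

### New results

**Theorem A.** Let $A$ be any unital simple C\*-algebra.

1. $H^n_{cb}(A,A)=0$ for all $n\ge1$.
2. Every C\*-algebra $B$ with $d_{cb}(A,B)<1+\varepsilon_0$ is \*-isomorphic to $A$. Here $\varepsilon_0>0$ is a universal constant.

Put $X=[2/3,3/4]$.

**Theorem B.**

1. There are a constant $L$ and unital separable exact C\*-algebras $A_t$, $t\in X$, on one separable Hilbert space, each with exactly one nontrivial ideal, such that
$$d_{cb}(A_s,A_t)\le(1+L|s-t|)^2,\qquad d_{KK}(A_s,A_t)\le 2L|s-t|.$$
Each $A_t$ is isomorphic, or even linearly isometric, to only countably many $A_s$.
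2. There are continuum many pairwise non-isometric unital separable exact C\*-algebras, any two of which satisfy $d_{cb}(A,B)=1$.

**Theorem C.**

1. There are continuum many pairwise non-isomorphic unital simple separable exact C\*-algebras such that any two have, for every $\varepsilon>0$, unital copies in $\mathcal O_2$ with $d_{KK}<\varepsilon$. Any two are $\varepsilon$-isomorphic for every $\varepsilon>0$, and satisfy $\ell^\infty(A)/c_0(A)\cong\ell^\infty(B)/c_0(B)$.
2. For every $\varepsilon>0$ there are non-isomorphic *stably finite* unital simple separable exact C\*-algebras with $d_{KK}<\varepsilon$.

Thus Problem 1 has a positive answer for unital simple algebras and a negative answer for separable algebras. Problem 2 has a negative answer even for simple exact algebras. Theorems B and C strengthen the non-conjugacy in [O1] to non-isomorphism.

By Theorem A, the algebras in Theorem C satisfy $d_{cb}\ge1+\varepsilon_0$. So the bound for $d_{KK}$ in terms of $d_{cb}$ in [RR, Theorem B] has no converse. We make no claim about cochains that are merely bounded.

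### Method and credit

Our starting point is the idea of Cameron, Christensen, Sinclair, Smith, White and Wiggins [CCSSWW]. They encode a perturbation of a crossed product by a cocycle that is *uniformly* small over the group. A unitary that is diagonal over the group then turns uniform smallness into complete closeness of whole algebras. They choose groups for which the cocycle must be trivial, and obtain stability. We run the mechanism with nontrivial cocycles of the free group.

The cocycles come from the representations of Pytlik and Szwarc [PS]. These representations, Fell absorption and a tensor-norm test are also used in [O1]. The new ingredient in our counterexamples is an abstract isomorphism invariant that recovers the deformation parameter up to countable ambiguity and survives passage to simple algebras. It combines property (T) with the Akemann–Ostrand property, as Skandalis [Sk] did for another purpose.

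Theorem A uses the row averaging of Christensen and Sinclair [SS]. The new point is that simplicity makes suitable averages converge *in norm*. The separation argument is in the spirit of the proofs of Powers averaging by Haagerup and Kennedy.

Ideals are closed and two-sided. An unadorned C\*-tensor product is minimal.

## 2. Simple algebras: proof of Theorem A

Let $A\subseteq B(H)$ be unital and simple, and let $\mathcal I$ be its injective envelope [Ham]. This is an injective C\*-algebra containing $A$ unitally. It is *rigid*: the only unital completely positive (ucp) map $\mathcal I\to\mathcal I$ fixing $A$ pointwise is the identity.

A *row* is a finite family $b=(b_j)$ in $A$ with $\sum b_jb_j^*=1$.

**Lemma 1.** Let $y\in\mathcal I_+$ and $c\ge0$. If $\|\sum b_jyb_j^*\|\ge c$ for every row $b$, then $y\ge c1$.

*Proof.* Assume $c>0$. Let $\mathcal K$ be the convex cone of finite sums $\sum a_j(y-c)a_j^*$ with $a_j\in A$.

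Suppose that such a sum is $\le-\delta1$ with $\delta>0$. Then $h=\sum a_ja_j^*$ satisfies $ch\ge\delta1$, so $b_j=h^{-1/2}a_j$ defines a row. We get
$$0\le\sum b_jyb_j^*\le c-\delta h^{-1}\le c-\delta/\|h\|,$$
contrary to the hypothesis. So $\mathcal K$ misses the open cone of negative invertible elements of $\mathcal I_{sa}$. By Hahn–Banach, some state $f$ of $\mathcal I$ is nonnegative on $\mathcal K$.

Let $(\pi_f,\xi_f)$ be its GNS representation, and let $\Psi$ be the compression of $\pi_f$ to $H_0=\overline{\pi_f(A)\xi_f}$. Since $f(a(y-c)a^*)\ge0$ for $a\in A$, we have $\Psi(y)\ge c1$. The restriction $\Psi|_A$ is a unital representation, and it is faithful because $A$ is simple. By injectivity its inverse extends to a ucp map $\Psi':B(H_0)\to\mathcal I$. Rigidity gives $y=\Psi'\Psi(y)\ge c1$. ∎

Fix a ucp map $E:B(H)\to\mathcal I$ extending the inclusion of $A$. It is an $A$-bimodule map. Let $\sigma:A\to B(K)$ be a unital representation. For $V\in B(H,K)$ and a row $b$, put
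$$q(V)=E(V^*V),\qquad \|V\|_E=\|q(V)\|^{1/2},\qquad V_b=\sum_j\sigma(b_j)Vb_j^*.$$
Then $\|\cdot\|_E$ is a seminorm, being the supremum of the seminorms $f(q(\cdot))^{1/2}$ over states $f$.

**Lemma 2.** For every $W\in B(H,K)$ there are rows $b^{(k)}$ such that the sequence $V_k=W_{b^{(k)}}$ is $\|\cdot\|_E$-Cauchy, $\|V_k\|_E\le\|W\|$, and
$$\|\sigma(a)V_k-V_ka\|_E\to0\qquad(a\in A).$$

*Proof.* The operator row $(\sigma(b_j))$ is a contraction, so $V_b^*V_b\le\sum b_jV^*Vb_j^*$. Hence
$$q(V_b)\le\sum b_jq(V)b_j^*.\tag{1}$$
In particular $\|W_b\|_E\le\|W\|$.

The set $\mathcal C=\{W_b:b\text{ a row}\}$ is convex and is invariant under all the maps $V\mapsto V_b$. Put $c=\inf_{V\in\mathcal C}\|V\|_E^2$. By (1) and Lemma 1, every $V\in\mathcal C$ satisfies the operator inequality $q(V)\ge c1$. Therefore, for $V,V'\in\mathcal C$,
$$0\le q(V-V')=2q(V)+2q(V')-4q\Big(\frac{V+V'}2\Big)\le\big(2\|V\|_E^2+2\|V'\|_E^2-4c\big)1.\tag{2}$$

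Choose $V_k\in\mathcal C$ with $\|V_k\|_E^2\to c$. By (2) this sequence is Cauchy. If $u\in A$ is unitary, then $\sigma(u)V_ku^*$ lies in $\mathcal C$ and has the same seminorm as $V_k$. By (2) again,
$$\|\sigma(u)V_k-V_ku\|_E=\|\sigma(u)V_ku^*-V_k\|_E\to0.$$
The unitaries span $A$. ∎

Let $C^n_{cb}$ be the space of completely bounded $n$-linear maps $A^n\to A$ in the sense of Christensen and Sinclair, with $C^0_{cb}=A$. The groups $H^n_{cb}(A,A)$ are the cohomology of the differential
$$\begin{aligned}\partial\varphi(a_1,\dots,a_{n+1})={}&a_1\varphi(a_2,\dots,a_{n+1})+\sum_{i=1}^n(-1)^i\varphi(\dots,a_ia_{i+1},\dots)\\&+(-1)^{n+1}\varphi(a_1,\dots,a_n)a_{n+1}.\end{aligned}$$
The next statement contains Theorem A(1).

**Proposition 3.** For $n\ge1$ and $\varphi\in C^n_{cb}$ there is $\psi\in C^{n-1}_{cb}$ with
$$\|\psi\|_{cb}\le\|\varphi\|_{cb},\qquad\|\varphi-\partial\psi\|_{cb}\le\|\partial\varphi\|_{cb}.$$

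*Proof.* Write $\mathbf a=(a_1,\dots,a_{n-1})$. The Christensen–Sinclair representation theorem [SS, Chapter 1] gives
$$\varphi(\mathbf a,x)=\Theta(\mathbf a)\sigma(x)W.$$
Here $\sigma$ is a unital representation on some $K$, $W:H\to K$ is a contraction, and $\Theta:A^{n-1}\to B(K,H)$ is multilinear with $\|\Theta\|_{cb}\le\|\varphi\|_{cb}$. For $n=1$, $\Theta$ is a single operator.

For $V\in B(H,K)$ put $\chi_V(\mathbf a)=E(\Theta(\mathbf a)V)$. Applying the Schwarz inequality $E(Y)^*E(Y)\le E(Y^*Y)$ at each matrix level gives
$$\|\chi_V\|_{cb}\le\|\varphi\|_{cb}\|V\|_E.\tag{3}$$

Take $b^{(k)}$ and $V_k$ from Lemma 2. The maps
$$\chi_{V_k}(\mathbf a)=\sum_j\varphi(\mathbf a,b^{(k)}_j)\,b_j^{(k)*}$$
take values in $A$. By (3) they converge in cb-norm to some $\chi\in C^{n-1}_{cb}$ with $\|\chi\|_{cb}\le\|\varphi\|_{cb}$. Also by (3), for $x\in A$,
$$\sum_j\varphi(\mathbf a,xb^{(k)}_j)\,b_j^{(k)*}-\chi_{V_k}(\mathbf a)x=E\big(\Theta(\mathbf a)(\sigma(x)V_k-V_kx)\big)\longrightarrow0.$$
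Expanding $\partial\varphi$ therefore gives
$$\sum_j\partial\varphi(a_1,\dots,a_n,b_j^{(k)})\,b_j^{(k)*}\longrightarrow\big(\partial\chi-(-1)^n\varphi\big)(a_1,\dots,a_n).$$
Each map on the left has cb-norm at most $\|\partial\varphi\|_{cb}$, because the row $b^{(k)}$ and its adjoint column are contractions. This bound passes to pointwise limits. Take $\psi=(-1)^n\chi$. ∎

*Proof of Theorem A(2).* Let $T:A\to B$ satisfy $\|T\|_{cb}=1$ and $\|T^{-1}\|_{cb}<1+\varepsilon_0$. We use two results of [RR, Propositions 2.4 and 2.1].

* If $\|T^{-1}\|_{cb}<\sqrt2$, then $T(1)$ is invertible in $B^{**}$, with inverse of norm at most $\|T^{-1}\|_{cb}(2-\|T^{-1}\|_{cb}^2)^{-1/2}$. In particular $B$ is unital.
* For each $\eta>0$ there is $\delta>0$ such that, for every unital linear isomorphism $S$ of unital operator algebras with $\|S\|_{cb},\|S^{-1}\|_{cb}\le1+\delta$, the bilinear map $S(ab)-S(a)S(b)$ has cb-norm less than $\eta$.

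Apply these with $S=T(1)^{-1}T$. If the universal constant $\varepsilon_0$ is small enough, the associative product
$$m(a,b)=S^{-1}(S(a)S(b))=ab+\varphi(a,b)$$
on $A$ has $\eta:=\|\varphi\|_{cb}\le1/10$.

We now run the iteration of Johnson and Raeburn–Taylor (see [SS, Chapter 7]). Associativity gives
$$\partial\varphi(a,b,c)=\varphi(\varphi(a,b),c)-\varphi(a,\varphi(b,c)),$$
so $\|\partial\varphi\|_{cb}\le2\eta^2$. Take $\psi$ from Proposition 3 and put $U=\mathrm{id}+\psi$. Then
$$Um(a,b)-U(a)U(b)=(\varphi-\partial\psi)(a,b)+\psi(\varphi(a,b))-\psi(a)\psi(b)$$
has cb-norm at most $4\eta^2$. So the associative product $Um(U^{-1}\cdot,U^{-1}\cdot)$ differs from the product of $A$ by at most $4\eta^2/(1-\eta)^2\le\eta/2$ in cb-norm.

Iterating yields maps $U_k$ with $\|U_k-\mathrm{id}\|_{cb}\le2^{-k}\eta$. The products $U_k\cdots U_0$ converge to a map $\Phi$ with $\|\Phi-\mathrm{id}\|_{cb}\le e^{2\eta}-1<1$ and $\Phi(m(a,b))=\Phi(a)\Phi(b)$. Thus $S\Phi^{-1}:A\to B$ is an algebra isomorphism. By Gardner's theorem [Ga], C\*-algebras that are isomorphic as algebras are \*-isomorphic. ∎

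## 3. A path of close algebras

Let $F$ be the free group on two generators, with word length $|\cdot|$ and regular representation $\lambda_F$.

**Lemma 4** ([PS]). For $0\le t<1$ there are unitary representations $\pi_t$ of $F$ on $\ell^2F$, given by real matrices, with the following properties.

* The vector $\delta_e$ is cyclic, and $\langle\pi_t(g)\delta_e,\delta_e\rangle=t^{|g|}$.
* Each $\pi_t(g)-\lambda_F(g)$ has finite rank.
* There is $L$ such that $\sup_g\|\pi_s(g)-\pi_t(g)\|\le\frac L2|s-t|$ for $s,t\in X$.

*Proof.* We recall the computation, in the form given in [O1]. Put $w=\sqrt{1-t^2}$, $\xi_e=\delta_e$ and $\xi_x=t\xi_{\bar x}+w\delta_x$, where $\bar x$ is $x$ with its last letter deleted. These vectors are total and satisfy $\langle\xi_x,\xi_y\rangle=t^{|x^{-1}y|}$. Define $\pi_t(g)\xi_x=\xi_{gx}$.

Let $g\neq e$. The operator $\pi_t(g)\lambda_F(g)^*$ sends $\delta_g$ to $\xi_g$. For $y\ne g$ it sends $\delta_y$ to $w^{-1}(\xi_y-t\xi_{y'})$, where $y'$ is the neighbour of $y$ towards $g$ in the Cayley tree. So it fixes $\delta_y$ for $y$ off the segment $[e,g]$. On $\ell^2[e,g]$ it equals
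$$\operatorname{diag}(1,w,\dots,w)\,(1-tZ^*)^{-1}\operatorname{diag}(w,\dots,w,1)-tZ,$$
where $Z$ is the truncated shift towards $g$. Since $\|Z\|\le1$, this is Lipschitz in $t\in X$, uniformly in $g$. ∎

Fix an infinite torsion-free hyperbolic group $\Gamma$ with property (T), for example a torsion-free cocompact lattice in $Sp(2,1)$. It contains a copy of $F$, which we fix. Let $\lambda,\rho$ be the left and right regular representations of $\Gamma$, and put
$$P=C^*_r(\Gamma),\qquad Q=C^*(\lambda_g:g\in F)\cong C^*_r(F).$$
We use the following known facts.

* The nontrivial conjugacy classes of $\Gamma$ are infinite. The algebras $P$ and $Q$ are simple with unique tracial state [dlH], and are exact [BO, §5.3].
* **(AO)** The map $\lambda_g\otimes\rho_h\mapsto\lambda_g\rho_h$ extends to a \*-homomorphism from $P\otimes C^*(\rho(\Gamma))$ to the Calkin algebra of $\ell^2\Gamma$ ([Sk], [BO, Chapter 15]).

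Put $H=\ell^2F\otimes\ell^2\mathbb N$ and $v_t=\pi_t\otimes1$. Choosing right coset representatives gives a map $f:\Gamma\to F$ with $f(gx)=gf(x)$ for $g\in F$. Let $e_x$ be the projection onto $\mathbb C\delta_x$, and define diagonal unitaries
$$W_t=\sum_{x\in\Gamma}v_t(f(x))\otimes e_x\quad\text{on }H\otimes\ell^2\Gamma.$$
Then $\phi_t(a)=W_t(1\otimes a)W_t^*$ is a unital representation of $Q$, with
$$\phi_t(\lambda_g)=v_t(g)\otimes\lambda_g\qquad(g\in F).$$
The cocycle $g\mapsto v_t(g)v_s(g)^*$ is uniformly small by Lemma 4, and so
$$\|\phi_s-\phi_t\|_{cb}\le2\|W_s-W_t\|\le L|s-t|.$$

For $t\in X$ define
$$J=K(H)\otimes P,\qquad A_t=J+\phi_t(Q).$$
This is the reduced crossed product $(K(H)+\mathbb C1)\rtimes_{\operatorname{Ad}v_t}F$ with its ideal $K(H)\otimes Q$ enlarged to $J$.

The algebra $\phi_t(Q)$ multiplies $J$. It meets $J$ trivially, since $Q$ is simple and $1\notin J$. So $A_t$ is a unital separable C\*-algebra, and
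$$0\to J\to A_t\xrightarrow{\,q_t\,}Q\to0$$
is split by $\phi_t$. Both $J$ and $Q$ are simple, and $J$ is essential because it acts nondegenerately. Hence $J$ is the only nontrivial ideal of $A_t$.

Split extensions of exact algebras are exact, so
$$D=K(H)+\big(K(\ell^2F)+C^*_r(F)\big)\otimes1$$
is exact. By Lemma 4, every $A_t$ is a unital subalgebra of the separable exact algebra $\mathcal B=D\otimes P$. In particular $A_t$ is exact.

Define a unital linear map $T_{s,t}:A_s\to A_t$ by
$$T_{s,t}(a)=a+(\phi_t-\phi_s)(q_s(a)).$$
Its inverse is $T_{t,s}$. Writing $\iota$ for the inclusion into $\mathcal B$, we have
$$\|T_{s,t}-\iota\|_{cb}\le L|s-t|.\tag{4}$$
This gives both distance estimates in Theorem B(1). For the second, note that a contraction within $\delta$ of a subspace is within $2\delta$ of its unit ball.

## 4. An invariant that detects the parameter

Let $C=C^*(\Gamma)$ be the full group C\*-algebra, with canonical unitaries $u_g$. For any C\*-algebra $A$ put
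$$N(A)=\ker\,(A\otimes_{\max}C\to A\otimes C).$$

For $0<r<1$, the function equal to $r^{|g|}$ on $F$ and to $0$ off $F$ is positive definite on $\Gamma$. Multiplication by it defines a ucp map $m_r:C\to C$. The map $M_r=\mathrm{id}\otimes m_r$ is continuous on both tensor products, so it preserves $N(A)$.

A \*-homomorphism $A\to B$ induces a \*-homomorphism $N(A)\to N(B)$ commuting with every $M_r$. If $G$ is nuclear, then $N(G)=0$ and
$$N(A\otimes G)=N(A)\otimes G,\tag{5}$$
with $M_r$ acting on the first factor.

Let $I$ be a minimal nonzero ideal of $N(A)$, with annihilator $I^\perp$ in $N(A)$. Define
$$\kappa(I)=\sup\{r\in(0,1):M_r(N(A))\subseteq I+I^\perp\},$$
with $\sup\emptyset=0$. Let $\Sigma(A)$ be the set of all these numbers $\kappa(I)$. It is an isomorphism invariant of $A$. Distinct minimal ideals are orthogonal, so **$\Sigma(A)$ is countable whenever $A$ is separable**.

**Proposition 5.** For every $t\in X$, the number $1/(\sqrt3\,t)$ belongs to $\Sigma(A_t)$.

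*Proof.* **Step 1: a minimal ideal.** By property (T), $C$ contains the Kazhdan projection. In every unitary representation it acts as the projection onto the invariant vectors. Let $p\in P\otimes_{\max}C$ be its image under $u_g\mapsto d_g:=\lambda_g\otimes u_g$. In $P\otimes C$ this representation of $\Gamma$ is a multiple of the regular one, by Fell absorption, so it has no nonzero invariant vectors. Thus $p\in N(P)$.

Let $\Pi_0$ be the representation $\lambda_g\otimes u_h\mapsto\lambda_g\rho_h$ of $P\otimes_{\max}C$. Then $\Pi_0(p)$ is the projection onto the conjugation-invariant vectors, that is, onto $\mathbb C\delta_e$. In particular $p\ne0$.

Suppose $\omega$ is a state with $\omega(p)=1$. Then $\omega(d_gx)=\omega(x)=\omega(xd_g)$ for all $g$ and $x$. So $\omega(\,\cdot\otimes1)$ is a tracial state of $P$, and must be the canonical trace $\tau$. It follows that
$$\omega(\lambda_g\otimes u_h)=\tau(\lambda_{gh^{-1}}).$$
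Hence there is only one such state, and $p(P\otimes_{\max}C)p=\mathbb Cp$. The ideal $I_0\subseteq N(P)$ generated by $p$ is therefore simple. Since $\delta_e$ is cyclic, $\Pi_0$ maps $I_0$ isomorphically onto $K(\ell^2\Gamma)$.

By (5), $N(J)=K(H)\otimes N(P)$, and this is an ideal of $N(A_t)$. So $I=K(H)\otimes I_0$ is a minimal ideal of $N(A_t)$. We compute $\kappa(I)$.

**Step 2: reduction to $Q$.** Let $\Pi$ be the representation of $A_t\otimes_{\max}C$ on $H\otimes\ell^2\Gamma$ given by $a\otimes u_h\mapsto a(1\otimes\rho_h)$. It maps $I$ isomorphically onto the compact operators. Consequently $I^\perp=N(A_t)\cap\ker\Pi$, and
$$I+I^\perp=\{x\in N(A_t):\Pi(x)\text{ is compact}\}.$$

Since the extension defining $A_t$ splits,
$$N(A_t)=N(J)+(\phi_t\otimes\mathrm{id})(N(Q)).$$
Both summands are $M_r$-invariant. By (AO), $\Pi_0(N(P))\subseteq K(\ell^2\Gamma)$, so $\Pi(N(J))$ consists of compact operators.

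On the other hand, $\Pi\circ(\phi_t\otimes\mathrm{id})$ is an infinite multiple of the representation
$$\Lambda:Q\otimes_{\max}C\to B(\ell^2F\otimes\ell^2\Gamma),\qquad\Lambda(\lambda_g\otimes u_h)=\pi_t(g)\otimes\lambda_g\rho_h.$$
So its range contains no nonzero compact operator. Therefore $M_r(N(A_t))\subseteq I+I^\perp$ if and only if $\Lambda M_r$ vanishes on $N(Q)$. Equivalently,
$$\text{the ucp map }\Lambda M_r\text{ factors through }Q\otimes C.\tag{6}$$

**Step 3: (6) holds if $3r^2t^2<1$.** Consider the representation
$$U(g,h)=\pi_t(g)\otimes\lambda_g\rho_h\otimes\pi_r(h)$$
of $F\times F$, and the vectors $\zeta_x=\delta_e\otimes\delta_x\otimes\delta_e$ for $x\in\Gamma$. Their orbits together span a dense subspace, because
$$U(g,h)\zeta_{g^{-1}xh}=\pi_t(g)\delta_e\otimes\delta_x\otimes\pi_r(h)\delta_e.$$

The coefficient $\langle U(g,h)\zeta_x,\zeta_x\rangle$ equals $t^{|g|}r^{|h|}$ if $gx=xh$, and is zero otherwise. For fixed $x$, the relation $gx=xh$ determines each of $g,h$ from the other. Also $t^{2|g|}r^{2|h|}\le(rt)^{2|g|}+(rt)^{2|h|}$. There are $4\cdot3^{n-1}$ words of length $n\geq1$, so
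$$\sum_{g,h\in F}|\langle U(g,h)\zeta_x,\zeta_x\rangle|^2\le2\sum_{g\in F}(rt)^{2|g|}<\infty.$$

A square-summable positive definite function is a coefficient of the regular representation (Godement; [Di, 13.8.6]). Hence $U$ is weakly contained in the regular representation of $F\times F$, and defines a representation of $Q\otimes C^*_r(F)$.

Let $\mathbb E:C\to C^*_r(F)$ be the quotient map onto $C^*_r(\Gamma)$ followed by the canonical expectation. Compressing $U\circ(\mathrm{id}\otimes\mathbb E)$ to $\ell^2F\otimes\ell^2\Gamma\otimes\delta_e$ gives $\Lambda M_r$. This proves (6).

**Step 4: (6) implies $3r^2t^2\le1$.** By Fell absorption, $\lambda_g\mapsto\lambda_g\otimes u_g$ defines a \*-homomorphism $Q\to Q\otimes C$. Compose it with the map in (6) and with the vector state of $\delta_e\otimes\delta_e$. The result is a state of $Q$ taking the value $(rt)^{|g|}$ at $\lambda_g$. Haagerup's inequality [Haa] now gives
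$$4\cdot3^{n-1}(rt)^n\le\Big\|\sum_{|g|=n}\lambda_g\Big\|\le(n+1)(4\cdot3^{n-1})^{1/2}.$$
Taking $n$-th roots and letting $n\to\infty$ gives $\sqrt3\,rt\le1$.

Since $1/(\sqrt3\,t)<1$ for $t\in X$, Steps 2–4 show that $\kappa(I)=1/(\sqrt3\,t)$. ∎

### Proof of Theorem B

(1) If $A_s\cong A_t$, then $1/(\sqrt3\,s)$ lies in the countable set $\Sigma(A_t)$. So for fixed $t$ there are only countably many such $s$.

Suppose that $A_s$ and $A_t$ are linearly isometric. Then they are Jordan \*-isomorphic [Ka]. Since $A_t$ is prime, a Jordan isomorphism onto it is an isomorphism or an anti-isomorphism [He]. But $A_t$ is generated by real matrices, so transposition is an anti-automorphism of $A_t$. Hence $A_s\cong A_t$. The other assertions were proved in Section 3.

(2) For $t\in X$ put $S_t=(\mathbb Q\cap X)\cup\{t\}$. Let $B_t$ be the unitization of the $c_0$-sum $\bigoplus_{s\in S_t}A_s$. It is separable and exact. Since $A_t$ is a direct summand of $B_t$, the algebra $N(A_t)$ is a direct summand of $N(B_t)$, compatibly with the maps $M_r$. So
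$$1/(\sqrt3\,t)\in\Sigma(B_t).\tag{7}$$
Each isomorphism class therefore contains $B_t$ for only countably many $t$, and there are continuum many classes.

A Jordan \*-isomorphism $B_t\to B_{t'}$ preserves minimal central projections, and these are the units of the summands. So it matches the summands bijectively. By the argument in (1), matched summands are isomorphic. Thus isometric algebras $B_t$ and $B_{t'}$ are isomorphic.

Finally, fix $t,t'$ and $\varepsilon>0$. Partition $X$ into finitely many nondegenerate intervals of length less than $\varepsilon$. Each meets $S_t$ and $S_{t'}$ in countably infinite sets. So there are enumerations $(s_n)$ of $S_t$ and $(s_n')$ of $S_{t'}$ with $|s_n-s_n'|<\varepsilon$. They realize $B_t$ and $B_{t'}$ as unital subalgebras of
$$\mathcal B_1=c_0(\mathbb N,\mathcal B)+\mathbb C1.$$
The maps $T_{s_n,s_n'}$ are unital. Applying them coordinatewise gives a linear bijection $T:B_t\to B_{t'}$, and by (4),
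$$\|T-\iota\|_{cb}\le L\varepsilon,\qquad\|T^{-1}-\iota\|_{cb}\le L\varepsilon.\tag{8}$$
Hence $d_{cb}(B_t,B_{t'})=1$. ∎

## 5. Simple counterexamples: proof of Theorem C

We use an inductive limit in the style of Goodearl and Dadarlat [Da]. Fix a unital separable nuclear C\*-algebra $R$ and unital \*-homomorphisms $\sigma_n:R\to D_n$. Assume that each $D_n$ is unital, separable, simple and nuclear, and that every tail of $(\sigma_n)$ separates the points of $R$. Put
$$G_0=\mathbb C,\qquad G_n=G_{n-1}\otimes M_2(D_n),\qquad p_n=\operatorname{diag}(1,0)\in M_2(D_n).$$

For a unital subalgebra $A\subseteq R$, define unital embeddings $\gamma_n:A\otimes G_{n-1}\to A\otimes G_n$ by
$$\gamma_n(a\otimes x)=a\otimes x\otimes p_n+1\otimes x\otimes\operatorname{diag}(0,\sigma_n(a)).\tag{9}$$
Let $\mathcal G(A)$ be the inductive limit. It is a unital subalgebra of the separable nuclear algebra $\mathcal G(R)$, so it is separable and exact.

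**Lemma 6.** The algebra $\mathcal G(A)$ is simple, and $\Sigma(A)\subseteq\Sigma(\mathcal G(A))$.

*Proof.* A nonzero ideal of $\mathcal G(A)$ contains a nonzero $y\in A\otimes G_n$ for some $n$. Choose $m>n$ with $(\sigma_m\otimes\mathrm{id})(y)\ne0$. Multiply the image of $y$ in $A\otimes G_m$ by
$$1\otimes p_{n+1}\otimes\dots\otimes p_{m-1}\otimes(1-p_m).$$
The product is a nonzero element of the simple unital subalgebra $1\otimes G_m$. So the ideal contains 1.

By the universal property,
$$\mathcal G(A)\otimes_{\max}C=\varinjlim\,(A\otimes G_n)\otimes_{\max}C.$$
An ideal of an inductive limit is the limit of its preimages. Since the minimal tensor product preserves inclusions, the preimage of $N(\mathcal G(A))$ at stage $n$ is $N(A\otimes G_n)=N(A)\otimes G_n$.

The second summand in (9) is a \*-homomorphism factoring through the nuclear algebra $G_n$, so it induces zero on $N$. The connecting maps on $N(A)\otimes G_{n-1}$ are therefore just $z\mapsto z\otimes p_n$. Thus
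$$N(\mathcal G(A))\cong N(A)\otimes G,\qquad G=\varinjlim\,(G_n,\ x\mapsto x\otimes p_{n+1}),$$
with $M_r$ acting on the first factor.

The algebra $G$ is simple and nuclear. So $I\mapsto I\otimes G$ is an isomorphism between the ideal lattices of $N(A)$ and $N(A)\otimes G$ [BO, §9.4]. It preserves minimal ideals, annihilators and sums. By slicing, $M_r\otimes\mathrm{id}$ has range in $(I+I^\perp)\otimes G$ exactly when $M_r$ has range in $I+I^\perp$. Hence $\kappa(I\otimes G)=\kappa(I)$. ∎

### Proof of Theorem C(1)

Take $R=D_n=\mathcal O_2$ and $\sigma_n=\mathrm{id}$. Every unital separable exact algebra $A$ embeds unitally in $\mathcal O_2$, and any two such embeddings are approximately unitarily equivalent [KP]. Changing the embedding therefore replaces each $\gamma_n$ by an approximately unitarily equivalent map. By Elliott's intertwining argument [Rø, §2.3], the isomorphism class of $\mathcal G(A)$ does not depend on the embedding.

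By (7) and Lemma 6, the algebras $\mathcal G(B_t)$ are simple, and $1/(\sqrt3\,t)\in\Sigma(\mathcal G(B_t))$. So they fall into continuum many isomorphism classes.

Given $t,t'$ and $\varepsilon$, place $B_t$ and $B_{t'}$ in $\mathcal B_1$ as in (8), and embed $\mathcal B_1$ unitally in $R$. Tensoring (8) with identity maps gives
$$d_{KK}(B_t\otimes G_n,\,B_{t'}\otimes G_n)\le2L\varepsilon\qquad\text{for all }n.$$
By density, $d_{KK}(\mathcal G(B_t),\mathcal G(B_{t'}))\le2L\varepsilon$ inside $\mathcal G(R)$. This last algebra embeds unitally in $\mathcal O_2$, which proves the first assertion.

Now let $A,B$ be two of these algebras, embedded with $d_{KK}(A,B)<\varepsilon$. For each $a\in A$ of norm one choose a contraction $\theta(a)\in B$ within $\varepsilon$ of $a$, and extend $\theta$ by positive homogeneity. Then
$$\|\theta(a)\|\le\|a\|,\qquad\|\theta(a)-a\|\le\varepsilon\|a\|.$$
On the unit ball, $\theta$ preserves the norm and the \*-algebra operations up to $4\varepsilon$, and its image is $2\varepsilon$-dense in the unit ball of $B$. So $\theta$ is a $4\varepsilon$-isomorphism.

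Finally, take a sequence of pairs of embeddings of $A$ and $B$ whose distances tend to zero. They induce embeddings of $\ell^\infty(A)/c_0(A)$ and $\ell^\infty(B)/c_0(B)$ into $\ell^\infty(\mathcal O_2)/c_0(\mathcal O_2)$ with the same range. ∎

### Proof of Theorem C(2)

The cone over $\mathcal O_2$ is quasidiagonal by Voiculescu's theorem [BO, §7.3], so it embeds in some $\prod M_{k_n}/\bigoplus M_{k_n}$. Let $R$ be the unitization of its preimage in $\prod M_{k_n}$. Then $R$ is separable, nuclear and residually finite-dimensional, and there is a unital surjection $\beta:R\to\mathcal O_2$. Let $(\sigma_n)$ be a separating sequence of finite-dimensional unital representations of $R$, each repeated infinitely often. The $G_n$ are now matrix algebras.

Embed $\mathcal B$ unitally in $\mathcal O_2$, and put $R_t=\beta^{-1}(A_t)$. By the Choi–Effros theorem, $\beta$ has a ucp section. So the sequence
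$$0\to\ker\beta\to R_t\to A_t\to0$$
stays exact under the minimal tensor product with $C$, as it does under the maximal one. Since $\ker\beta$ is nuclear, the snake lemma shows that $\beta$ induces an isomorphism $N(R_t)\cong N(A_t)$. This isomorphism commutes with the maps $M_r$.

By Proposition 5 and Lemma 6, $\mathcal G(R_t)$ is simple and $1/(\sqrt3\,t)\in\Sigma(\mathcal G(R_t))$. Each stage $R_t\otimes G_n$ has a tracial state, and hence so does the limit. Being simple, $\mathcal G(R_t)$ is stably finite.

For $x\in M_k(R_s)$, the distance from $x$ to $M_k(R_t)$ equals the distance from its image under $\beta$ to $M_k(A_t)$. By (4), this is at most $L|s-t|\,\|x\|$. Consequently
$$d_{KK}(\mathcal G(R_s),\mathcal G(R_t))\le2L|s-t|.$$
For fixed $t$, these two algebras are non-isomorphic for all but countably many $s$, and in particular for some $s$ arbitrarily close to $t$. ∎
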